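\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\src}{\mathrm{src}}
\newcommand{\tgt}{\mathrm{tgt}}
\newcommand{\g}{\mathfrak g}
\let\epsilon\varepsilon
\let\phi\varphi

\begin{document}

\title[Horospherically invariant random subgroups]{Horospherically invariant random subgroups and the Stuck--Zimmer theorem}
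\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a center-free simple Lie group whose real rank is at least three, or whose restricted root system is $A_2$, and let $N$ be a maximal unipotent subgroup. We prove that a random closed subgroup of $G$ whose law is invariant under conjugation by $N$ alone is almost surely equal to $G$, a lattice, or contained in a proper parabolic subgroup. For these groups this is a common generalization of three results: the Stuck--Zimmer theorem, the Zariski dense case of its stationary version due to Fr\k{a}czyk and Gelander, and the theorem that a Zariski dense discrete subgroup containing a lattice of $N$ is a lattice.

The theorem has a deterministic form. A Zariski dense discrete subgroup that is recurrent under $N$ with positive density is a lattice. Moreover, in an infinite-sheeted cover of a compact locally symmetric space of $G$, the thin part has density zero along every horosphere.
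\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected center-free simple Lie group of real rank at least two, and let $P=MAN$ be a minimal parabolic subgroup. The group $G$ acts by conjugation on the compact space $\Sub(G)$ of its closed subgroups. Several rigidity theorems say that a subgroup with enough recurrence under this action is a lattice. Stuck and Zimmer \cite{SZ} proved that a $G$-invariant probability measure on $\Sub(G)$ is carried by $\{e\}$, $G$ and the lattices. Fr\k{a}czyk and Gelander \cite{FG} extended this to stationary measures on discrete subgroups, which amounts to assuming invariance only under $P$. Gekhtman, Machado, Solan and Yifrach \cite{GMSY} made their theorem effective. For the parallel story in products of simple groups see \cite{BGL,DGGHL,MY}.

Two further results suggest that the diagonal group $A$ is not needed, and that the phenomenon is a unipotent one. Glasner and Lederle \cite{GL} showed that in an arithmetic group of $\Q$-rank at least two, a subgroup that is recurrent under every element, a \emph{boomerang}, is central or of finite index. For $\SL_n(\Z)$ their proof uses recurrence only under unipotent elements. These elements have to lie in the lattice, so the method does not reach cocompact lattices or general discrete subgroups. The second result was conjectured by Margulis, proved in most cases by Oh \cite{Oh}, and proved in general by Benoist and Miquel \cite{BM}. It says that a Zariski dense discrete subgroup containing a lattice of a horospherical subgroup is itself a lattice. Such a subgroup is a periodic point for the action of the horospherical group on $\Sub(G)$.

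Our main theorem treats all $N$-invariant measures on $\Sub(G)$ at once, as the theorems of Dani and Ratner do on a homogeneous space. We prove it under the following assumption.
\begin{equation}\tag{$*$}\label{eq:star}
\text{$G$ has real rank at least $3$, or its restricted root system is $A_2$.}
\end{equation}
This includes $\PSL_n(\R)$ for every $n\ge 3$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:star}, and let $\mu$ be an $N$-invariant Borel probability measure on $\Sub(G)$. Then $\mu$-almost every subgroup is equal to $G$, or is a lattice in $G$, or is contained in a proper parabolic subgroup that contains $N$.
\end{theorem}

The last alternative occurs, for instance, for lattices of $N$. There are countably many conjugacy classes of lattices in $G$. An ergodic $\mu$ carried by lattices therefore comes from a single quotient $G/\Gamma$, where it is homogeneous by \cite{Dani,Ratner}. The theorem fails in rank one, as the closed horocycles on a cusped surface of infinite area show.

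If $\mu$ is $G$-invariant, the theorem applies to every conjugate of $N$ and gives the Stuck--Zimmer theorem. If $\mu$ is $P$-invariant, it shows that stationary random Zariski dense discrete subgroups are lattices. If $\mu$ is carried by a periodic orbit, it gives Margulis' conjecture for the horospherical group $N$.

We deduce Theorem \ref{thm:main} from a statement about a single discrete subgroup $\Lambda$. Call a bounded function $\phi$ on $G/\Lambda$ \emph{$G$-continuous} if $\|\phi\circ g-\phi\|_\infty\to0$ as $g\to e$. Call a sequence $(\mu_j)$ of probability measures on $G/\Lambda$ \emph{asymptotically $N$-invariant} if $\int(\phi\circ n-\phi)\,d\mu_j\to0$ for every such $\phi$ and every $n\in N$. The basic example is the uniform measure on $F_jx_j$, where $(F_j)$ is a left F\o lner sequence in $N$ and the points $x_j\in G/\Lambda$ are arbitrary. Let $\Omega=Pw_0P$ be the open Bruhat cell.

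\begin{theorem}\label{thm:single}
Assume \eqref{eq:star}. Let $\Lambda<G$ be a discrete subgroup of infinite covolume, and let $(\mu_j)$ be an asymptotically $N$-invariant sequence on $G/\Lambda$. Then for every compact $C\subset\Omega$,
\[
\mu_j\bigl(\{g\Lambda \mid g\Lambda g^{-1}\cap C\neq\emptyset\}\bigr)\longrightarrow0 .
\]
\end{theorem}

A measurable set $E\subset N$ has \emph{positive upper Banach density} if $\limsup |E\cap F_j|/|F_j|>0$ for some left F\o lner sequence $(F_j)$. The next corollary is a counterpart of the theorem of \cite{GL} which needs no unipotent elements in the discrete group.

\begin{corollary}\label{cor:boom}
Assume \eqref{eq:star} and let $\Lambda<G$ be discrete. Suppose that for every neighborhood $O$ of $\Lambda$ in $\Sub(G)$, the set $\{n\in N\mid n\Lambda n^{-1}\in O\}$ has positive upper Banach density. If $\Lambda$ is Zariski dense, or is a nontrivial subgroup of a cocompact lattice, then $\Lambda$ is a lattice.
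\end{corollary}

Let $K$ be a maximal compact subgroup with $G=KAN$. Call $\Lambda$ \emph{uniformly discrete} if some identity neighborhood meets every conjugate of $\Lambda$ trivially. Subgroups of cocompact lattices have this property.

\begin{corollary}\label{cor:geom}
Assume \eqref{eq:star}. Let $\Lambda<G$ be uniformly discrete and of infinite covolume. Given $r>0$, let $T_r\subset G/\Lambda$ be the preimage of the set of points of $K\backslash G/\Lambda$ with injectivity radius at most $r$. Then $\mu_j(T_r)\to0$ for every asymptotically $N$-invariant sequence $(\mu_j)$. In particular, uniformly in $x\in G/\Lambda$:
\begin{enumerate}
\item for every left F\o lner sequence in $N$, the proportion of $n\in F_j$ with $nx\in T_r$ tends to $0$;
\item the Haar measure of $\{k\in K\mid akx\in T_r\}$ tends to $0$ as $a$ moves away from all the walls inside the positive Weyl chamber of $A$.
\end{enumerate}
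\end{corollary}

In \cite{FG,GMSY} the thin part is shown to be negligible for averages of a random walk. Part (1) concerns each individual horosphere. Part (2) concerns each individual $K$-orbit, with no averaging over $A$.

Behind these results is a theorem about arbitrary actions, in which no discreteness is assumed. We write $G_x$ for the stabilizer of a point $x$.

\begin{theorem}\label{thm:compact}
Assume \eqref{eq:star}. Let $X$ be a compact metrizable $G$-space, and let $\mu$ be an $N$-invariant probability measure on $X$. If $G_x$ meets $\Omega$ for a set of $x$ of positive measure, then $X$ carries a $G$-invariant probability measure.
\end{theorem}

If one diagonal element is added to the invariance group, the argument works for all simple groups of higher rank and all horospherical subgroups.

\begin{theorem}\label{thm:gibbs}
Let $G$ have real rank at least two. Let $e\ne d\in A$ and put $V=\{g\in G\mid d^{-j}gd^{j}\to e \text{ as } j\to\infty\}$. Let $\nu$ be a probability measure on a compact metrizable $G$-space, invariant under $d$ and $V$. If $G_x$ is Zariski dense for $\nu$-almost every $x$, then $\nu$ is $G$-invariant.
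\end{theorem}

We do not know whether Theorem \ref{thm:main} holds for the rank two groups of types $B_2$, $BC_2$ and $G_2$, or for horospherical subgroups smaller than $N$. In both cases we lack an analogue of Lemma \ref{lem:projection}. We also do not decide whether every nontrivial boomerang in a cocompact lattice has finite index.

\subsection*{Comparison to other proofs.}
We use two deep results: the Nevo--Zimmer structure theorem \cite{NZ} and property (T). The idea of applying the former to random subgroups comes from \cite{FG}. It is applied on $G/\Lambda$ itself, together with property (T), in \cite{GMSY}.

The structure theorem requires a $P$-invariant measure. One can produce such a measure by averaging $\mu$ over $A$, but the stabilizers may become trivial in the limit. We therefore keep track of something weaker than stabilizers. A \emph{link} records that points typical for $\mu$ are close, along their $G$-orbits, to points typical for a second $N$-invariant measure. The main step is to show that links in all directions survive along one ray in $A$. A Hopf argument turns them into invariance under $P$, and the links then exclude the projective factors of the structure theorem.

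To carry links along the ray we move two opposite horospheres by a common Levi subgroup. In \cite{Oh,BM} the same move is applied to a pair of horospherical lattices, and is followed by homogeneous dynamics and the construction of a $\Q$-form. We have no lattices to work with. We use instead a second moment estimate, modelled on Kaufman's proof \cite{Kau} of Marstrand's projection theorem. The principle that self-approaches of a horosphere yield invariance in diagonal directions is familiar from the study of horospherical measures; see \cite{LL} and the references there.

\subsection*{Organization of the paper.}
Section \ref{sec:prelim} fixes notation and recalls the Nevo--Zimmer theorem. Links are introduced in Section \ref{sec:links}. Section \ref{sec:slide} contains the second moment estimate and its application. In Section \ref{sec:hopf} we pass from links to $G$-invariance and prove Theorem \ref{thm:gibbs}. The other results are proven in Section \ref{sec:proof}.

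\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is connected, center-free and simple of real rank at least two, and $X$ is a compact metrizable $G$-space. We identify $G$ with the identity component of the real algebraic group $\mathrm{Aut}(\g)$. For the structure theory see \cite{Knapp}.

Let $\Pi$ be the set of simple restricted roots, and $\g_\xi$ the root space of a root $\xi$. For $\alpha\in\Pi$, let $\alpha^\vee$ be its coroot and $s_\alpha$ its reflection. Let $(\omega_\alpha)$ be the basis of $\Lie(A)$ dual to $\Pi$. An element $a\in A$ is \emph{dominant} if $\alpha(\log a)\ge0$ for all $\alpha\in\Pi$. We fix a Euclidean norm on $\g$ for which the root spaces are orthogonal.

For $I\subset\Pi$, let $P_I=L_IV_I$ be the standard parabolic subgroup whose Levi factor $L_I$ has simple roots $I$. Let $\bar V_I$ be the unipotent radical of the opposite parabolic. Let $\Omega_I$ be the open Bruhat cell of $L_I$ with respect to $P\cap L_I$. The maximal standard parabolic subgroups are $Q_\alpha=P_{\Pi\setminus\{\alpha\}}$. Note that $\Omega_I\cap Q_\alpha=\emptyset$ for $\alpha\in I$.

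The set $V_IL_I\bar V_I$ is Zariski open. Its elements decompose uniquely as
\[
g=v_I(g)\,l_I(g)\,\bar v_I(g),
\]
and the three components are regular functions of $g$.

\begin{lemma}\label{lem:bruhat}
Let $g\in G$, $I\subset\Pi$ and $\alpha\in\Pi$.
\begin{enumerate}
\item The map $v\mapsto v_I(gv)$ is a diffeomorphism between two open conull subsets of $V_I$.
\item If $g\notin Q_\alpha$ then $L_{\{\alpha\}}\subset\overline{PgP}$.
\item If $l\in L_I$, $\bar v\in\bar V_I$ and $l\bar v\in Q_\alpha$, then $l\in Q_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map in (1) is the action of $g$ on $G/L_I\bar V_I$, read in the chart given by $V_I$.

For (2), write $PgP=(Ps_{\gamma_1}P)\cdots(Ps_{\gamma_k}P)$ using a reduced word. The root $\alpha$ occurs among the $\gamma_i$, and the closure of $Ps_\gamma P$ is $P_{\{\gamma\}}$.

For (3), conjugate by the powers of an element of $A$ that centralizes $L_I$ and contracts $\bar V_I$.
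\end{proof}

We use the following standard form of Borel's density theorem \cite{Fur76}.

\begin{lemma}\label{lem:borel}
Let a connected group act on a finite dimensional real vector space $E$ by unipotent transformations. Every finite invariant measure on $E$, or on a Grassmannian of $E$, is carried by the fixed points. In particular, every finite $N$-invariant measure on $G/Q_\alpha$ is carried by the point $eQ_\alpha$.
\end{lemma}

\begin{lemma}\label{lem:overgroup}
Let $T<G$ be a closed subgroup containing $N$.
\begin{enumerate}
\item Either $T=G$, or $T<Q_\alpha$ for some $\alpha\in\Pi$.
\item $MT$ is a closed subgroup, normalized by $P$.
\item If $T$ preserves a finite measure $\lambda$ on $X$, then $MT$ preserves $\int_M m\lambda\,dm$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Bruhat decomposition, $T$ is generated by $N$ and $T\cap N_G(A)$. Let $R<T$ be generated by the groups $wNw^{-1}$ with $w\in T\cap N_G(A)$. It is normalized by $T$ and by $P$, so its normalizer is a parabolic subgroup $P_I$ containing $T$. If $I=\Pi$ then $R=G$. This proves (1).

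Since $R$ contains every $P_I$-conjugate of $N$, we have $P_I=RMA$. Hence $T=R\,(T\cap MA)$. So $MT=RMA'$, where $A'$ is the projection of $T\cap MA$ to $A$. This gives (2).

For (3), note that $R$ preserves each $m\lambda$. If $a\in A'$, choose $m_0\in M$ with $m_0a\in T$. Then $am\lambda=mm_0^{-1}\lambda$, so $a$ preserves the average.
\end{proof}

\begin{theorem}[{Nevo--Zimmer \cite[Thm.~1]{NZ}}]\label{thm:NZ}
Let $\nu$ be a $P$-invariant probability measure on $X$ that is not $G$-invariant. Then there are $\alpha\in\Pi$, a $G$-invariant Borel set $X_0$ with $\nu(X_0)>0$, and a $G$-equivariant Borel map $\pi\colon X_0\to G/Q_\alpha$.
\end{theorem}

The theorem in \cite{NZ} says that an ergodic stationary measure, for an admissible step distribution, is either invariant or has some $G/Q$ with $Q$ a proper parabolic as a factor. Let us explain the passage to the form above.

Take a bi-$K$-invariant step distribution. By a theorem of Furstenberg (see \cite{NZ99}), the map $\nu\mapsto\hat\nu=\int_Kk\nu\,dk$ is an affine bijection from $P$-invariant to stationary probability measures. If $\hat\nu$ were $G$-invariant it would equal $\nu$. So for some $\alpha$, a positive proportion of the ergodic components of $\hat\nu$ have $G/Q_\alpha$ as a factor. By Lemma \ref{lem:borel}, each factor map sends the corresponding component of $\nu$ to the point $eQ_\alpha$. Hence it assigns to $x$ the conditional measure over $x$ of $\int_Kk\nu\otimes\delta_{kQ_\alpha}\,dk$, which is a point mass. The factor maps thus fit together into one measurable map. By \cite[Prop.~B.5]{Zim} it may be taken strictly equivariant on an invariant Borel set $X_0$, and then $\nu(X_0)=\hat\nu(X_0)>0$.

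\section{Links}\label{sec:links}

Define $\src,\tgt\colon X\times G\to X$ by $\src(x,g)=x$ and $\tgt(x,g)=gx$. For a measure $\tau$ on $X\times G$ we write $\src\,\tau$ and $\tgt\,\tau$ for its images, and $|\tau|$ for its total mass.

\begin{definition}
Let $\nu$ be a finite $N$-invariant measure on $X$. A \emph{link} of $\nu$ is a Borel measure $\tau$ on $X\times G$ such that
\[
\src\,\tau\le\nu\qquad\text{and}\qquad\tgt\,\tau\le\nu'
\]
for some finite $N$-invariant measure $\nu'$. The link has \emph{cost at most $\kappa$} if $\nu'$ can be chosen with $\nu'(X)\le\kappa$. It lies \emph{over} $C\subset G$ if it is carried by $X\times C$.
\end{definition}

\begin{example}\label{ex:stab}
For compact $C\subset G$, the set $X_C=\{x\mid G_x\cap C\ne\emptyset\}$ is closed. There is a Borel map $\delta\colon X_C\to C$ with $\delta(x)x=x$. The image of $\nu|_{X_C}$ under $x\mapsto(x,\delta(x))$ is a link of $\nu$ over $C$. It has mass $\nu(X_C)$ and cost at most $\nu(X)$.
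\end{example}

\subsection*{Basic properties of links}
Two properties follow directly from the definition.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item For $p\in P$, the map $(x,g)\mapsto(px,pgp^{-1})$ takes a link of $\nu$ over $C$ to a link of $p\nu$ over $pCp^{-1}$, with the same mass and the same bound on the cost.
\item Fix a compact set $C$ and constants $c,\kappa$. The $N$-invariant probability measures that have a link over $C$ of mass at least $c$ and cost at most $\kappa$ form a convex, weak-$*$ closed set.
\end{enumerate}
\end{lemma}

For $\alpha\in\Pi$, let $E_\alpha(\nu)$ be the essential union of the sets $\{d(\src\,\tau)/d\nu>0\}$, over all links $\tau$ of $\nu$ over $G\setminus Q_\alpha$. Taking a countable sum with small weights, we obtain one link over $G\setminus Q_\alpha$ whose source is equivalent to $\nu|_{E_\alpha(\nu)}$. By Lemma \ref{lem:basic}(1), every element of $P$ that preserves $\nu$ preserves $E_\alpha(\nu)$ up to a null set.

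\begin{definition}
We call $\nu$ \emph{totally linked} if $E_\alpha(\nu)$ is conull for every $\alpha\in\Pi$.
\end{definition}

The next lemma puts a link in a position where it survives a diagonal flow.

\begin{lemma}\label{lem:levi}
Let $I\subset\Pi$ and $\epsilon>0$. Let $C\subset G$ be a compact set such that $L_I\subset\overline{PgP}$ for every $g\in C$. There are a compact set $C'\subset\Omega_I\bar V_I$ and a constant $\kappa_0$ with the following property.

Suppose that $\nu$ has a link $\tau$ over $C$ of cost at most $\kappa$. Then for every dominant $a\in A$ centralizing $L_I$, the measure $a\nu$ has a link over $C'$ of mass at least $(1-\epsilon)|\tau|$ and cost at most $\kappa_0\kappa$.
\end{lemma}

\begin{proof}
The set $O=V_I\Omega_I\bar V_I$ is Zariski open. It is invariant under $P$ on the left and under $P\cap L_I$ on the right. For $g\in C$ it meets $\overline{PgP}$, hence $PgP=P\,gV_I\,(P\cap L_I)$, hence $gV_I$. Therefore $gv\in O$ for almost every $v\in V_I$.

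Let $\lambda$ be the normalized Haar measure on a ball of $V_I$. By compactness of $C$ there is a compact set $\mathcal K\subset\{(g,v)\in C\times V_I\mid gv\in O\}$ whose fibers over $C$ all have $\lambda$-measure at least $1-\epsilon$. Restrict $\tau\otimes\lambda$ to the set where $(g,v)\in\mathcal K$, and push it forward by
\[
(x,g,v)\longmapsto\bigl(v^{-1}x,\ l_I(gv)\,\bar v_I(gv)\bigr).
\]
The resulting measure $\tau'$ has mass at least $(1-\epsilon)|\tau|$. Also $\src\,\tau'\le\int v^{-1}\nu\,d\lambda(v)=\nu$.

The target point is $v_I(gv)^{-1}gx$. By Lemma \ref{lem:bruhat}(1) and compactness of $\mathcal K$, for fixed $g$ the law of $v_I(gv)$ is bounded by a constant multiple of the Haar measure on a compact subset of $V_I$. Neither the constant nor the subset depends on $g$. So if $\tgt\,\tau\le\nu'$ with $\nu'$ invariant under $N$, then $\tgt\,\tau'\le\kappa_0\nu'$.

The link $\tau'$ lies over a set $C'=C_1\exp(D)$, where $C_1\subset\Omega_I$ is compact and $D$ is a closed ball in $\Lie(\bar V_I)$. For $a$ as in the statement we have $aC'a^{-1}\subset C'$. Now apply Lemma \ref{lem:basic}(1).
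\end{proof}

The measure $\nu'$ in the definition of a link may be unrelated to $\nu$. By going across a link and coming back along a different branch, we can return to $\nu$.

\begin{lemma}\label{lem:self}
Suppose that $E_\alpha(\nu)$ is conull. Then there is a finite measure $\tau$ on $X\times(G\setminus Q_\alpha)$ such that $\src\,\tau$ is equivalent to $\nu$ and $\tgt\,\tau\ll\nu$.
\end{lemma}

\begin{proof}
Write $Q=Q_\alpha$. Take a link over $G\setminus Q$ whose source is equivalent to $\nu$ and whose target is at most $\nu'$. Let $N$ act on $X\times G$ by $n(x,g)=(x,ng)$. Average the link against a probability measure on $N$ equivalent to Haar measure. We obtain a link $\tau_1$ over $G\setminus Q$ with the same source, with $\tgt\,\tau_1\le\nu'$, and with $N$-invariant measure class. In particular, $\tgt\,\tau_1$ is equivalent to the restriction of $\nu'$ to an $N$-invariant set.

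Disintegrate $\tau_1=\int\tau_z\,d(\tgt\,\tau_1)(z)$ over the map $\tgt$. Let $\lambda_z$ be the image of $\tau_z$ under $(x,g)\mapsto gQ$. For each $n\in N$, the measures $n\lambda_z$ and $\lambda_{nz}$ are equivalent for almost every $z$. So the set $Z$ on which $\lambda_z$ is a point mass is $N$-invariant, and $z\mapsto\lambda_z$ is an $N$-equivariant map $Z\to G/Q$. This map sends $\nu'|_Z$ to a finite $N$-invariant measure that gives no mass to $eQ$. By Lemma \ref{lem:borel}, $Z$ is null.

Now consider $\int\tau_z\otimes\tau_z\,d(\tgt\,\tau_1)(z)$. It is a measure on pairs $(x_1,g_1),(x_2,g_2)$ with $g_1x_1=g_2x_2$. Restrict it to the set where $g_1Q\ne g_2Q$, and let $\tau$ be its image under the map to $(x_1,g_2^{-1}g_1)$. The target point is $x_2$, so $\tgt\,\tau\le\nu$. Since almost no $\lambda_z$ is a point mass, $\src\,\tau$ is equivalent to $\nu$.
\end{proof}

\section{Moving a link along a ray}\label{sec:slide}

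In this section we assume \eqref{eq:star}. Then the Dynkin diagram has an end vertex $\beta$ that is joined to its only neighbor $\alpha$ by a simple edge. The roots in the span of $\alpha,\beta$ are $\pm\alpha,\pm\beta,\pm(\alpha+\beta)$. They are conjugate under the Weyl group, so their root spaces have a common dimension $k$. For these roots write $U_\xi=\exp\g_\xi$. Put
\[
I=\{\alpha,\beta\},\qquad N_I=N\cap L_I,\qquad V=U_\beta U_{\alpha+\beta},\qquad V'=U_\alpha U_{\alpha+\beta}.
\]
The groups $V$ and $V'$ are abelian, and $N_I=U_\alpha\ltimes V=U_\beta\ltimes V'$. We will move along
\[
a_t=\exp\bigl(t(2\omega_\alpha-\omega_\beta)\bigr),\qquad t\ge0 .
\]
In $\SL_3(\R)$ we have $a_t=\mathrm{diag}(e^t,e^{-t},1)$, and $V\cong\R^2$ is the unipotent part of the last column.

\begin{lemma}\label{lem:roots}
\begin{enumerate}
\item We have $\xi(\log a_t)\ge0$ for every root $\xi$ of $V_I$.
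\item There is $c>0$ with $|[Y,Z]|\ge c|Y||Z|$ for all $Y\in\g_\alpha$ and $Z\in\g_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_\alpha,c_\beta\geq 0$ be the coefficients of $\alpha,\beta$ in $\xi$. The root $s_\beta\xi$ is positive, and its $\beta$-coefficient is $c_\alpha-c_\beta$. Hence $2c_\alpha-c_\beta\ge0$, which is (1).

A nonzero $Y\in\g_\alpha$ belongs to an $\mathfrak{sl}_2$-triple with semisimple element $\alpha^\vee$. Since $\beta(\alpha^\vee)=-1$, the map $\mathrm{ad}\,Y$ is injective on $\g_\beta$. Now (2) follows by compactness.
\end{proof}

\subsection{A second moment estimate}
Think of the measure $\sigma$ below as being carried by a discrete set of positive density in each $V$-orbit. The lemma says that long thin boxes of volume one around these points overlap little, provided that their common direction is random.

\begin{lemma}\label{lem:projection}
Let $\mu$ be a finite $N$-invariant measure on $X$. Let $\rho$ be a compactly supported measure on $X\times N_I$ whose first marginal is at most $\mu$, and let $\sigma$ be the image of $\rho$ under $(x,n)\mapsto nx$. Let $B\subset V$ and $B_0\subset U_\alpha$ be compact. Then there is a constant $c$ with the following property.

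Whenever $a\in A$ satisfies $\alpha(\log a)=2t$ and $\beta(\log a)=-t$ for some $t\ge0$, the measure
\[
\sigma_a=\int_{B_0}\int_B \eta\,a\,u\,\sigma\ d\eta\,du
\]
has a density with respect to $a\mu$, and the norm of this density in $L^2(a\mu)$ is at most $c$. The same holds with $(\alpha,\beta,V)$ replaced by $(\beta,\alpha,V')$.
\end{lemma}

\begin{proof}
The proof is symmetric in $\alpha$ and $\beta$. Implied constants will not depend on $a$.

Write $n=u_0v$ with $u_0\in U_\alpha$ and $v\in V$. The element $u_0$ is bounded, so it can be absorbed into $u$ by enlarging $B_0$. We may therefore assume that $\rho$ is carried by $X\times V$. Identify $V$ with $\g_\beta\oplus\g_{\alpha+\beta}$, write it additively, and denote its action on $X$ by a dot. We may also assume that $B$ is a ball centered at $0$. Disintegrate $\rho=\int\delta_x\otimes\rho_x\,d\mu(x)$. Each $\rho_x$ has mass at most $1$ and is carried by a fixed ball $\{|v|\le R\}$, with $R\ge1$.

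For $u=\exp Y$, conjugation by $au$ acts on $V$ by
\begin{equation}\label{eq:conj}
\zeta=(\zeta',\zeta'')\longmapsto\bigl(e^{-t}\zeta',\ e^{t}(\zeta''+[Y,\zeta'])\bigr).
\end{equation}
This map preserves volume. Let $D_u$ be the preimage of $B$ under it. It is a symmetric convex set with the same volume as $B$. The $V$-invariance of $\mu$ gives
\[
\int_B\eta\,a\,u\,\sigma\,d\eta=au\int_{D_u}\eta\,\sigma\,d\eta=au\,(F_u\mu),
\]
where
\[
F_u(y)=\int_V\rho_{(-\zeta)\cdot y}(\zeta-D_u)\,d\zeta .
\]
Since $au\mu=a\mu$, it suffices by the Cauchy--Schwarz inequality to bound $\int_{B_0}\|F_u\|^2_{L^2(\mu)}\,du$.

Expand $F_u(y)^2$ as an integral over $\zeta_1,\zeta_2\in V$. Substitute $x=(-\zeta_1)\cdot y$ and $\zeta=\zeta_2-\zeta_1$. We obtain
\[
\|F_u\|^2_2=\int_X\int_V\iint \vol\bigl((v_1+D_u)\cap(v_2-\zeta+D_u)\bigr)\,d\rho_x(v_1)\,d\rho_{(-\zeta)\cdot x}(v_2)\,d\zeta\,d\mu(x).
\]
The volume in the integrand is at most $\vol(B)$. It vanishes unless $\zeta+v_1-v_2\in2D_u$. Put $p(\zeta)=\vol\{u\in B_0\mid\zeta\in2D_u\}$. Integrating over $u$ first, we get
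\begin{equation}\label{eq:second}
\int_{B_0}\|F_u\|_2^2\,du\le\vol(B)\,\mu(X)\int_V\ \sup_{|v|\le2R}p(\zeta+v)\,d\zeta .
\end{equation}

By \eqref{eq:conj}, the condition $\zeta\in2D_u$ implies $|\zeta'|\ll e^t$ and $|\zeta''+[Y,\zeta']|\ll e^{-t}$. As $Y$ is bounded, it also implies $|\zeta''|\ll1+|\zeta'|$. By Lemma \ref{lem:roots}(2), for a given $\zeta$ the admissible $Y$ form a set of diameter $\ll e^{-t}/|\zeta'|$. Hence
\[
p(\zeta)\ll\min\bigl\{1,\ (e^t|\zeta'|)^{-k}\bigr\}.
\]
So the region $|\zeta'|\le4R$ contributes $O(1)$ to the integral on the right of \eqref{eq:second}. On the rest of $V$ the integrand is $\ll(e^t|\zeta'|)^{-k}$, and it vanishes unless $|\zeta''|\ll|\zeta'|\ll e^t$. This part contributes
\[
\ll\int_{|\zeta'|\ll e^t}(e^t|\zeta'|)^{-k}\,|\zeta'|^k\,d\zeta'\ll1 .\qedhere
\]
\end{proof}

\subsection{The link survives}

\begin{proposition}\label{prop:slide}
Let $\mu$ be an $N$-invariant probability measure that has a nonzero link over a compact subset of $\Omega_I\bar V_I$. Then there are a compact set $C\subset G\setminus Q_\alpha$ and constants $c,\kappa>0$ such that, for every $t\ge0$, the measure $a_t\mu$ has a link over $C$ of mass at least $c$ and cost at most $\kappa$.
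\end{proposition}

\begin{proof}
Let $\tau$ be the given link, with $\tgt\,\tau\le\mu'$ for a finite $N$-invariant measure $\mu'$. Fix $w\in L_I$ representing $s_\alpha s_\beta s_\alpha$. Then $w\alpha=-\beta$ and $w\beta=-\alpha$. Every $g\in\Omega_I\bar V_I$ can be written uniquely as
\[
g=n'\,w\,m\,\bar v\,n,\qquad n,n'\in N_I,\quad m\in MA,\quad\bar v\in\bar V_I .
\]
The factors are continuous in $g$, so they are bounded on the support of $\tau$. For $(x,g)$ in this support, put
\[
y=nx,\qquad y'=n'^{-1}gx=wm\bar v\,y .
\]

\medskip\noindent\emph{Step 1: The new link.}
Every $u\in U_\alpha\setminus\{e\}$ has a Bruhat decomposition $u=\bar u_1s_u\bar u_2$ in $L_{\{\alpha\}}$. Here $\bar u_1,\bar u_2\in U_{-\alpha}$, and $s_u$ represents $s_\alpha$. The map $u\mapsto\bar u_2$ is a diffeomorphism onto $U_{-\alpha}\setminus\{e\}$, being the transition map between two charts of the flag manifold of $L_{\{\alpha\}}$. Put
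\[
u'=(wm)\,\bar u_2\,(wm)^{-1}\in U_\beta,\qquad a'_t=w\,s_\alpha(a_t)\,w^{-1}\in A .
\]
Then $\beta(\log a'_t)=2t$ and $\alpha(\log a'_t)=-t$. From $a_tu=(a_t\bar u_1a_t^{-1})\,s_u\,s_\alpha(a_t)\,\bar u_2$ we get
\begin{equation}\label{eq:rankone}
a'_t\,u'\,wm=wm\,s_\alpha(a_t)\,\bar u_2=w\,l\,a_tu,
\qquad l=m\,s_u^{-1}\,a_t\bar u_1^{-1}a_t^{-1}\in L_{\{\alpha\}} .
\end{equation}

Fix compact sets $B_0\subset U_\alpha\setminus\{e\}$, $B\subset V$ and $B'\subset V'$ of positive Haar measure. Let $(x,g)$ be distributed according to $\tau$. Independently, let $u\in B_0$, $\eta\in B$ and $\eta'\in B'$ be uniformly distributed. Define
\[
x_1=\eta\,a_t\,u\,y,\qquad x_1'=\eta'\,a'_t\,u'\,y' .
\]
By \eqref{eq:rankone} we have $x_1'=g_1x_1$, where
\[
g_1=\eta'\,w\,l\,\bar v_t\,\eta^{-1},\qquad\bar v_t=a_t\,u\bar vu^{-1}a_t^{-1}\in\bar V_I .
\]
Let $\tau_t$ be the distribution of $(x_1,g_1)$. Its mass is $|\tau|$.

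\medskip\noindent\emph{Step 2: All $\tau_t$ lie over one compact subset of $G\setminus Q_\alpha$.}
The element $l$ is bounded uniformly in $t$, because $a_t$ contracts $U_{-\alpha}$. So is $\bar v_t$, by Lemma \ref{lem:roots}(1). Since $V$ normalizes $\bar V_I$, the element $g_1$ stays in a compact subset $C$ of $(V'wL_{\{\alpha\}}V)\,\bar V_I$.

The set $V'wL_{\{\alpha\}}V$ is contained in $L_I$ and in $PwP\cup Pws_\alpha P$. Both $w$ and $ws_\alpha=s_\alpha s_\beta$ involve $s_\alpha$, so this set misses $Q_\alpha$. By Lemma \ref{lem:bruhat}(3), so does $C$.

\medskip\noindent\emph{Step 3: Both marginals are bounded in $L^2$.}
Apply Lemma \ref{lem:projection} to the distribution of $(x,n)$. It gives $\src\,\tau_t=f_t\,a_t\mu$, with $f_t$ bounded in $L^2(a_t\mu)$ uniformly in $t$.

Given $(x,g)$, the law of $u'$ is at most a constant times the Haar measure on a compact subset $B_0'\subset U_\beta$. Neither the constant nor $B_0'$ depends on $(x,g)$. Hence $\tgt\,\tau_t$ is at most a constant times
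\[
\int_{B_0'}\int_{B'}\eta'\,a'_t\,u'\,\sigma'\,d\eta'\,du',
\]
where $\sigma'$ is the distribution of $y'$. Apply the second form of Lemma \ref{lem:projection} to $\mu'$ and the distribution of $(gx,n'^{-1})$. It gives $\tgt\,\tau_t=f'_t\,a'_t\mu'$, with $f'_t$ bounded in $L^2(a'_t\mu')$ uniformly in $t$.

\medskip\noindent\emph{Conclusion.}
Let $b$ bound the squares of both $L^2$ norms, and put $h=4b/|\tau|$. Each of the sets $\{f_t\circ\src>h\}$ and $\{f'_t\circ\tgt>h\}$ has $\tau_t$-measure at most $b/h=|\tau|/4$. Remove them from $\tau_t$ and divide by $h$. The result has source at most $a_t\mu$ and target at most the $N$-invariant measure $a'_t\mu'$. It is a link of $a_t\mu$ over $C$, of mass at least $|\tau|/2h$ and cost at most $\mu'(X)$.
\end{proof}

\section{From links to invariance}\label{sec:hopf}

Assumption \eqref{eq:star} is not used in this section, and $\alpha$ again denotes any simple root.

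\subsection{The Hopf argument}
Let $e\ne d\in A$ be dominant. Put $J=\{\gamma\in\Pi\mid\gamma(\log d)=0\}$. In this section we write $L=L_J$, $V=V_J$ and $\bar V=\bar V_J$, with Lie algebras $\mathfrak l,\mathfrak v,\bar{\mathfrak v}$. Let $\pr\colon\g\to\mathfrak l$ be the projection along $\mathfrak v\oplus\bar{\mathfrak v}$. For $g\in VL\bar V$, define the subspace
\[
\mathfrak d(g)=\pr\bigl(\Ad(\bar v_J(g))\,\mathfrak v\bigr)\subset\mathfrak l .
\]
It satisfies
\begin{equation}\label{eq:equiv}
\mathfrak d(p\,g\,l)=\Ad(l)^{-1}\mathfrak d(g)\qquad(p\in P_J,\ l\in L).
\end{equation}

For $x\in X$, let $\nu_x$ be the weak-$*$ limit of $\frac1n\sum_{j<n}\delta_{d^jx}$, whenever this limit exists. The group $L$ commutes with $d$, and $d$ contracts $\bar V$. So the set of points where the limit exists is $L\bar V$-invariant, and
\begin{equation}\label{eq:stable}
\nu_{l\bar vx}=l\nu_x\qquad(l\in L,\ \bar v\in\bar V).
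\end{equation}
Let $S_x$ be the stabilizer of $\nu_x$ in $L$, and $\mathfrak s_x$ its Lie algebra. These are Borel functions of $x$.

\begin{lemma}\label{lem:hopf}
Let $\nu$ be a finite measure on $X$, invariant under $d$ and $V$. Then $\nu=\int\nu_x\,d\nu(x)$, and almost every $\nu_x$ is $V$-invariant. Moreover there is a conull Borel set $X'$ such that, whenever $x$ and $gx$ both lie in $X'$,
\[
\mathfrak d(g')\subset\mathfrak s_x\qquad\text{for all }g'\in gV\cap VL\bar V .
\]
\end{lemma}

\begin{proof}
By Birkhoff's theorem, the $\nu_x$ are the conditional measures of $\nu$ over the $d$-invariant sets. By Mautner's lemma, every $d$-invariant function in $L^2(\nu)$ is $V$-invariant. This proves the first two assertions. It also shows, with Fubini's theorem, that the set $X'$ of points $x$ satisfying $\nu_{vx}=\nu_x$ for almost every $v\in V$ is conull.

Let $x,gx\in X'$. For $v\in V$ with $gv\in VL\bar V$ we have
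\[
v_J(gv)^{-1}\,gx=l_J(gv)\,\bar v_J(gv)\,v^{-1}x .
\]
By Lemma \ref{lem:bruhat}(1) and \eqref{eq:stable}, this gives $\nu_{gx}=l_J(gv)\,\nu_x$ for almost every $v$. By continuity it holds for every $v$ with $gv\in VL\bar V$.

Now let $g'=v\,l\,\bar v\in gV\cap VL\bar V$ and $Y\in\mathfrak v$. For small $\epsilon$, the group $S_x$ contains
\[
l_J(g')^{-1}\,l_J(g'\exp\epsilon Y)=l_J\bigl(\exp(\epsilon\Ad(\bar v)Y)\bigr).
\]
Differentiating at $\epsilon=0$ gives $\pr(\Ad(\bar v)Y)\in\mathfrak s_x$.
\end{proof}

\begin{proposition}\label{prop:coroot}
Let $\nu$ be a finite measure on $X$, invariant under $d$ and $MN$. Let $\alpha\in\Pi\setminus J$, and suppose that $E_\alpha(\nu)$ is conull. Then $\nu$ is invariant under $\exp(\R\alpha^\vee)$.
\end{proposition}

\begin{proof}
The group $N_J=N\cap L$ preserves $\nu$. By \eqref{eq:stable}, $\mathfrak s_{nx}=\Ad(n)\mathfrak s_x$ for $n\in N_J$. So Lemma \ref{lem:borel} shows that $N_J$ normalizes $\mathfrak s_x$, and hence the identity component $S_x^\circ$, for almost every $x$.

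By the mean ergodic theorem there is a F\o lner sequence $(F_j)$ in $N_J$ such that the limit
\[
\lambda_x=\lim_j\frac1{|F_j|}\int_{F_j}n\nu_x\,dn=\lim_j\frac1{|F_j|}\int_{F_j}\nu_{nx}\,dn
\]
exists almost everywhere. We have $\nu=\int\lambda_x\,d\nu(x)$. Each $n\nu_x$ is invariant under $V$ and $S_x^\circ$. Hence the stabilizer $T_x$ of $\lambda_x$ in $G$ contains $S_x^\circ$ and $N=N_JV$. By Lemma \ref{lem:overgroup}(2), the Lie algebra $\mathfrak t_x$ of $MT_x$ is normalized by $P$. It contains $\mathfrak s_x$.

By Lemma \ref{lem:self}, for almost every $x$ there is $g\notin Q_\alpha$ such that $x$ and $gx$ both lie in the set $X'$ of Lemma \ref{lem:hopf}. So the inclusion $\mathfrak d(g')\subset\mathfrak t_x$ holds for all $g'\in gV\cap VL\bar V$. We have $PgP=P\,gV\,(P\cap L)$. By \eqref{eq:equiv}, the inclusion therefore holds on $PgP\cap VL\bar V$. By continuity it holds on $\overline{PgP}\cap VL\bar V$. By Lemma \ref{lem:bruhat}(2), this last set contains $\exp Z$ for every $Z\in\g_{-\alpha}\subset\bar{\mathfrak v}$.

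Choose $Y\in\g_\alpha\subset\mathfrak v$ and $Z\in\g_{-\alpha}$ with $[Z,Y]=\alpha^\vee$. Then
\[
\alpha^\vee=\pr\bigl(\Ad(\exp Z)Y\bigr)\in\mathfrak t_x .
\]
By Lemma \ref{lem:overgroup}(3), the measure $\int_Mm\lambda_x\,dm$ is invariant under $\exp(\R\alpha^\vee)$. Since $\nu$ is $M$-invariant, it is the integral of these measures over $x$.
\end{proof}

\subsection{A criterion for invariance}

\begin{theorem}\label{thm:criterion}
Let $\nu$ be a probability measure on $X$, invariant under $MN$ and under some dominant element of $A\setminus\{e\}$. If $\nu$ is totally linked, then it is $G$-invariant.
\end{theorem}

\begin{proof}
Among the dominant elements preserving $\nu$, choose $d$ for which the set $\Sigma=\{\gamma\in\Pi\mid\gamma(\log d)>0\}$ is maximal. It is nonempty. By Proposition \ref{prop:coroot}, $\nu$ is invariant under $\exp(\R\alpha^\vee)$ for every $\alpha\in\Sigma$.

Suppose that $\Sigma\ne\Pi$. The Dynkin diagram is connected, so some $\alpha\in\Sigma$ has a neighbor outside $\Sigma$. For small $\epsilon>0$, the element $d\exp(-\epsilon\alpha^\vee)$ preserves $\nu$ and is dominant. It is positive on $\Sigma$ and on that neighbor, which contradicts maximality. Thus $\Sigma=\Pi$, and $\nu$ is $P$-invariant.

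Suppose that $\nu$ is not $G$-invariant, and take $\pi\colon X_0\to G/Q_\alpha$ from Theorem \ref{thm:NZ}. Let $\tau$ be a link over $G\setminus Q_\alpha$ whose source is equivalent to $\nu$, with $\tgt\,\tau\le\nu'$. The measures $\nu|_{X_0}$ and $\nu'|_{X_0}$ are $N$-invariant. By Lemma \ref{lem:borel}, $\pi=eQ_\alpha$ almost everywhere with respect to both. So for $\tau$-almost every $(x,g)$ with $x\in X_0$,
\[
eQ_\alpha=\pi(gx)=g\pi(x)=gQ_\alpha .
\]
These pairs have positive measure and satisfy $g\notin Q_\alpha$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
After conjugating we may assume that $d$ is dominant, so that $V=V_J$. Let $x\in X'$ be a point with Zariski dense stabilizer. By Lemma \ref{lem:hopf}, $\mathfrak d(g)\subset\mathfrak s_x$ for all $g\in G_x\cap VL\bar V$. This condition on $g$ is Zariski closed in $VL\bar V$, so it holds on all of $VL\bar V$.

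The span of $\Ad(\bar V)\mathfrak v=\Ad(\bar VLV)\mathfrak v$ is a nonzero ideal, and so equals $\g$. Hence $\mathfrak s_x=\mathfrak l$. It follows that $\nu$ is invariant under $L^\circ V$, which contains $M^\circ AN$.

The average $\bar\nu$ of $\nu$ over the finite group $M/M^\circ$ is $P$-invariant. Its stabilizers are Zariski dense, so they meet $\Omega$. By Example \ref{ex:stab}, $\bar\nu$ is totally linked, and by Theorem \ref{thm:criterion} it is $G$-invariant. The bounded function $d\nu/d\bar\nu$ is $A$-invariant, hence $G$-invariant by Moore's theorem \cite[\S2.2]{Zim}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We assume \eqref{eq:star} from now on.

\subsection{Compact spaces}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
The set of points $x$ for which $G_x$ meets $\Omega$ is $\sigma$-compact and $P$-invariant. Restrict $\mu$ to this set, normalize, and average over $M$. We may thus assume that $\mu$ is $MN$-invariant and that $G_x$ meets $\Omega$ almost surely. By Example \ref{ex:stab}, $\mu$ has links of mass arbitrarily close to $1$ over compact subsets of $\Omega$. Since $\Omega=PgP$ for $g\in\Omega$, and $\Omega$ is dense, Lemma \ref{lem:levi} applies to these links for every subset of $\Pi$.

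Let $\alpha,\beta$ and $a_t$ be as in Section \ref{sec:slide}, and put
\[
b_t=\exp(2t\omega_\alpha)=\exp(t\omega_\beta)\,a_t .
\]
Let $\nu$ be a weak-$*$ limit point of the averages $\frac1n\sum_{t=1}^nb_t\mu$. It is invariant under $MN$ and $b_1$.

\medskip\noindent\emph{Step 1: $E_\gamma(\nu)$ is conull for every simple root $\gamma\ne\alpha$.}
The element $b_t$ is dominant and centralizes $L_{\{\gamma\}}$. Let $\epsilon>0$. By Lemma \ref{lem:levi}, all the measures $b_t\mu$ have links of mass at least $1-\epsilon$ and uniformly bounded cost over one compact subset of $\Omega_{\{\gamma\}}\bar V_{\{\gamma\}}$. This set misses $Q_\gamma$, by Lemma \ref{lem:bruhat}(3). By Lemma \ref{lem:basic}(2), $\nu$ has such a link too. Hence $\nu(E_\gamma(\nu))\ge1-\epsilon$.

\medskip\noindent\emph{Step 2: $E_\alpha(\nu)$ has positive measure.}
Lemma \ref{lem:levi} for $I=\{\alpha,\beta\}$ shows that $\mu$ satisfies the hypothesis of Proposition \ref{prop:slide}. So the measures $a_t\mu$ have links over one compact set $C\subset G\setminus Q_\alpha$, with mass bounded below and cost bounded above.

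By Lemma \ref{lem:bruhat}(2), we may apply Lemma \ref{lem:levi} to $C$ and the subset $\{\alpha\}$. The element $\exp(t\omega_\beta)$ is dominant and centralizes $L_{\{\alpha\}}$. Therefore the measures $b_t\mu$ have links over one compact subset of $\Omega_{\{\alpha\}}\bar V_{\{\alpha\}}\subset G\setminus Q_\alpha$, again with mass bounded below and cost bounded above. By Lemma \ref{lem:basic}(2), $\nu$ has a nonzero link over $G\setminus Q_\alpha$.

\medskip\noindent\emph{Conclusion.}
Let $\nu_0$ be the normalized restriction of $\nu$ to $E_\alpha(\nu)$. It is invariant under $MN$ and $b_1$. Restricting the links of $\nu$ to $E_\alpha(\nu)\times G$ shows that $\nu_0$ is totally linked. By Theorem \ref{thm:criterion}, it is $G$-invariant.
\end{proof}

\subsection{Discrete subgroups}

\begin{proof}[Proof of Theorem \ref{thm:single}]
The group $G$ has property (T), and $G/\Lambda$ has infinite volume. So $L^2(G/\Lambda)$ has no almost invariant vectors. By Eymard's characterization of co-amenability \cite{Eym}, the $C^*$-algebra of bounded $G$-continuous functions on $G/\Lambda$ has no $G$-invariant state.

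This algebra is the directed union of its separable $G$-invariant unital $C^*$-subalgebras. By compactness of the state space, one of these subalgebras has no invariant state. Its spectrum $X$ is a compact metrizable $G$-space with no invariant probability measure. There is a natural equivariant map $\iota\colon G/\Lambda\to X$.

Let $\mu$ be a weak-$*$ limit of a subsequence of $(\iota_*\mu_j)$. It is $N$-invariant, so $\mu(X_C)=0$ by Theorem \ref{thm:compact}. The stabilizer of $\iota(g\Lambda)$ contains $g\Lambda g^{-1}$. Hence $\iota$ maps the set in the statement into the closed set $X_C$. Its $\mu_j$-measure therefore tends to $0$ along the subsequence. Every subsequence has a further subsequence of this kind, and the theorem follows.
\end{proof}

\begin{lemma}\label{lem:zariski}
Let $\mu$ be an $N$-invariant probability measure on $\Sub(G)$. Then almost every $\Lambda$ is Zariski dense or is contained in some $Q_\alpha$.
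\end{lemma}

\begin{proof}
Consider the space of polynomials of degree at most $j$ on $\mathrm{End}(\g)$ that vanish on $\Lambda$. It is a Borel function of $\Lambda$ with values in a finite union of Grassmannians, and it is equivariant for conjugation. By Lemma \ref{lem:borel}, almost surely it is $N$-invariant for every $j$. So the Zariski closure $H$ of $\Lambda$ in $G$ is normalized by $N$.

The normalizer of $H$ contains both $N$ and $\Lambda$. By Lemma \ref{lem:overgroup}(1), either it lies in some $Q_\alpha$ or it equals $G$. In the second case $H$ is trivial or equal to $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:zariski}, we only have to consider Zariski dense subgroups $\Lambda\ne G$. Such a closed subgroup is discrete, because its Lie algebra is an ideal. It also meets $\Omega$. Since $\Omega$ is $\sigma$-compact, it suffices to fix a compact $C\subset\Omega$ and to show that almost every discrete subgroup in $Y=\{\Lambda\mid\Lambda\cap C\ne\emptyset\}$ is a lattice.

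By the mean ergodic theorem, there is a F\o lner sequence $(F_j)$ in $N$ such that the averages
\[
\frac1{|F_j|}\int_{F_j}1_Y(n\Lambda n^{-1})\,dn
\]
converge almost everywhere to the conditional expectation of $1_Y$ on the $N$-invariant sets. This limit is positive for almost every $\Lambda\in Y$. If such a $\Lambda$ is discrete, it is a lattice by Theorem \ref{thm:single}.
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
Choose an open identity neighborhood $W$ that meets every conjugate of $\Lambda$ trivially. The subgroups with this property form a closed invariant subset of $\Sub(G)$. Let $\mu$ be a limit point of the images of the $\mu_j$ under $g\Lambda\mapsto g\Lambda g^{-1}$. It is $N$-invariant and is carried by that subset.

We claim that $\mu$ is the point mass at $\{e\}$. Meeting a given open set is an open condition on a subgroup. So Theorem \ref{thm:single} shows that $\mu$-almost every $\Delta$ misses $\Omega$. By Lemma \ref{lem:zariski}, almost every $\Delta$ lies in some $Q_\alpha$. Fix $\alpha$, write $Q_\alpha=LV$ for its Levi decomposition, and consider the subgroups $\Delta<Q_\alpha$.

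Let $\delta=lv\in\Delta$. The conjugates $\exp(-t\omega_\alpha)\,\delta\exp(t\omega_\alpha)$ converge to $l$. Hence
\begin{equation}\label{eq:small}
l\in W\quad\Longrightarrow\quad\delta=e .
\end{equation}
Cover $L$ by countably many open sets $O$ with $O^{-1}O\subset W$. By \eqref{eq:small}, $\Delta$ has at most one element in $OV$. This element is a Borel function of $\Delta$, defined on a $V$-invariant set, and it is equivariant for conjugation by $V$. By Lemma \ref{lem:borel}, applied in $\mathrm{End}(\g)$, it almost surely centralizes $V$. Thus almost surely all of $\Delta$ centralizes $V$.

If $\delta=lv$ centralizes $V$, then so does the limit $l$ of its conjugates above. By duality under the Killing form, $l$ also centralizes the opposite group $\bar V$. These two groups generate $G$, so $l=e$. By \eqref{eq:small}, $\delta=e$. This proves the claim.

The set $T_r$ consists of the cosets $g\Lambda$ for which $g\Lambda g^{-1}$ meets a certain compact subset of $G\setminus W$. So the claim gives $\mu_j(T_r)\to0$.

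Part (1) follows by taking the uniform measures on $F_jx_j$, with arbitrary points $x_j$. For part (2), let $a_j\in A$ satisfy $\gamma(\log a_j)\to\infty$ for all $\gamma\in\Pi$. We must show that the measures $\int_K\delta_{a_jkx_j}\,dk$ are asymptotically $N$-invariant. For $n\in N$ we have $a_j^{-1}na_j\to e$. By the Iwasawa decomposition, $a_j^{-1}na_j=\bar p_jk_j$ with $k_j\in K$, $\bar p_j\in A\bar V_\emptyset$ and $\bar p_j\to e$. Then
\[
n\,a_jk=(a_j\bar p_ja_j^{-1})\,a_j\,k_jk,\qquad a_j\bar p_ja_j^{-1}\to e ,
\]
which gives the required invariance.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:boom}]
If $\Lambda$ is Zariski dense, choose a compact $C\subset\Omega$ whose interior meets $\Lambda$. If $\Lambda$ is a nontrivial subgroup of a cocompact lattice, choose a compact $C\subset G\setminus\{e\}$ whose interior meets $\Lambda$. In both cases the subgroups that meet $C$ form a neighborhood of $\Lambda$. So the set $\{n\in N\mid n\Lambda n^{-1}\cap C\ne\emptyset\}$ has positive upper Banach density. If $\Lambda$ had infinite covolume, this would contradict Theorem \ref{thm:single} in the first case and Corollary \ref{cor:geom}(1) in the second.
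\end{proof}

\end{document}
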